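\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{{\bf R}}
\newcommand{\T}{{\bf T}}
\newcommand{\Sp}{{\bf S}^2}
\newcommand{\one}{{\bf 1}}
\newcommand{\Tr}{{\cal T}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cH}{{\cal H}}
\newcommand{\gm}{\gamma}
\newcommand{\ep}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\stm}[1]{\medskip\noindent{\bf #1}}
\newcommand{\pf}{\smallskip\noindent{\it Proof.} }
\newcommand{\epf}{\hfill$\Box$\medskip}

\begin{document}

\title{On Strong Convergence to Equilibrium for Large Plane-Symmetric
Solutions of the Boltzmann Equation with Soft Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\begin{abstract}
We study the spatially inhomogeneous Boltzmann equation with cutoff soft
potentials, $-2<\gm<0$, for solutions that are periodic in one space variable
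and independent of the other two. The initial datum need only have finite mass,
energy and entropy, and the kernel is not truncated at small or at large
relative velocities. We prove that the DiPerna--Lions solutions conserve energy,
that their energy tails are controlled uniformly in time by the initial one, and
that they converge strongly in $L^1((1+|v|^2)dxdv)$ to the Maxwellian with the
mass, momentum and energy of the initial datum. We also show that after a fixed
time the density is bounded below by a positive constant. The proofs rest on a
pointwise bound for the mean optical depth, on weighted Bony functionals and on
an anisotropic moment inequality.
\end{abstract}

\section{Introduction}

A dilute gas in a periodic box is expected to approach the Maxwellian determined
by its mass, momentum and energy. For soft potentials this is hard to prove even
without spatial dependence, because fast particles collide rarely. In the
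homogeneous case, moment bounds that grow linearly in time were found by
Desvillettes \cite{D93}, and algebraic rates and uniform bounds for mollified
kernels were obtained in \cite{TV,DM}. Carlen, Carvalho and Lu \cite{CCL} treated
the singular kernels. They proved convergence in time average for all weak
solutions with more than $2+|\gm|$ moments, an algebraic rate under angular
cutoff for $-1\le\gm<0$, and lower bounds on the rate in terms of the initial
energy tail.

For inhomogeneous solutions, convergence is known near equilibrium
\cite{Caf,Guo}, and for solutions that are assumed to obey strong bounds
uniformly in time \cite{DV}; see \cite{HJKLP,Lee} for recent conditional results
at low regularity. For general data one has the solutions of DiPerna and Lions
\cite{DL89,DL91}. These approach {\em some} Maxwellian along subsequences of
times \cite{D90,Lions}, but its temperature is not identified. The conservation
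laws and the $H$-theorem do not prevent a vanishing fraction of the particles
from carrying a fixed part of the energy off to infinite velocity.

More is known when the solution depends on one space variable, thanks to a
functional introduced by Bony \cite{Bony}. Cercignani used it to construct weak
solutions that conserve energy, for kernels truncated at small relative
velocities \cite{C95} and for Maxwellian molecules \cite{C05}. Biryuk, Craig and
Panferov \cite{BCP} obtained strong solutions for bounded truncated kernels.
Recently Zhu \cite{Zhu} proved global well-posedness for hard spheres, with
pointwise bounds on every finite time interval.

Soft potentials differ from hard spheres at both ends of the velocity range. A
layer of mass $m$ and thermal speed $c$ has optical thickness of order
$mc^{\gm-1}$, so cold layers can be opaque however small their mass. And the
bulk of the gas slows a particle of speed $R$ only at the rate $R^\gm$, so
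that even rare collisions among fast particles could outweigh this friction over
long times.

In this paper we show that, in one space variable and for all $-2<\gm<0$, no
energy escapes, either in finite or in infinite time. It follows that solutions
of any size converge strongly to the correct Maxwellian. We assume no smallness,
regularity, positivity or additional moment, and no bound on the solution. We
know of no earlier result that identifies the limit for general inhomogeneous
data and soft potentials.

\subsection{The Boltzmann equation in one space variable}

Let $\T=\R/{\bf Z}$ and $v=(v_1,v_\perp)\in\R\times\R^2$. We consider
$$\Tr f:=\partial_tf+v_1\partial_xf=Q(f),\qquad
(t,x,v)\in(0,\infty)\times\T\times\R^3,\eqno({\rm B})$$
where
$$Q(f)=\int_{\R^3\times\Sp}B(z,\sigma)(f'f_*'-ff_*)\,d\sigma dv_*,$$
$$z=v-v_*,\qquad V=\frac{v+v_*}2,\qquad v'=V+\frac{|z|\sigma}2,\qquad
v_*'=V-\frac{|z|\sigma}2 .$$
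This is the equation on $\T^3\times\R^3$ for functions that do not depend on
$x_2,x_3$. With $\cos\theta=\sigma\cdot z/|z|$, we assume
\begin{equation}\label{kernel}
B(z,\sigma)=|z|^\gm b(\cos\theta),\qquad -2<\gm<0,\qquad
0<b_0\le b\le b_1<\infty .
\end{equation}
Replacing $b$ by its even part does not change $Q(f)$, so we take $b$ even.

A Galilean transformation and a change of units only multiply $b$ by a constant.
We may therefore suppose that $f_0\ge0$ satisfies
\begin{equation}\label{data}
\int_{\T\times\R^3}(1,v,|v|^2)f_0\,dxdv=(1,0,3),\qquad
H_0:=\int_{\T\times\R^3}f_0\log\frac{f_0}{M}\,dxdv<\infty,
\end{equation}
where $M(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$. We write $\br v=(1+|v|^2)^{1/2}$ and
$\|f\|_{L^1_s}=\int\br v^s|f|\,dxdv$.

\subsection{DiPerna--Lions solutions}

Choose smooth, rapidly decreasing $f_{0,n}>0$ with
$|\log f_{0,n}|\le C_n\br v^2$, of mass $1$, with $\int|v|^2f_{0,n}\le4$ and
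relative entropy at most $H_0+1$, such that $f_{0,n}\to f_0$ in $L^1_2$. The
approximate equations are
\begin{equation}\label{approx}
\Tr f_n=\int_{\R^3\times\Sp}\alpha_n\,b\,(f_n'f_{n*}'-f_nf_{n*})\,d\sigma dv_*,
\qquad
\alpha_n=\frac{|z|^\gm\one_{\{1/n\le|z|\le n\}}}{1+\rho_n(t,x)/n},
\end{equation}
with $\rho_n=\int f_ndv$ and $f_n(0)=f_{0,n}$. The right side grows at most
linearly in polynomially weighted $L^\infty$ norms. There is thus a unique global
positive solution. It is $C^1$ in $(t,x)$ and, with these derivatives, rapidly
decreasing in $v$. It satisfies the local conservation laws and the $H$-theorem.

We use two known results. Both hold on $\T^3\times\R^3$ for a class of kernels
that contains \eqref{kernel}.

\stm{Proposition 1.1} (DiPerna and Lions \cite{DL89,DL91}). {\it Along a
subsequence, $f_n(t)\rightharpoonup f(t)$ weakly in $L^1(\T\times\R^3)$ for every
$t\ge0$. Any such limit $f$ lies in $C([0,\infty);L^1)$, satisfies $f(0)=f_0$,
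and solves Eq.(B) in the renormalized sense: $\Tr\log(1+f)=Q(f)/(1+f)$.
Moreover $\sup_t\int f(\br v^2+|\log f|)dxdv<\infty$ and}
\begin{equation}\label{diss}
\int_0^\infty\!\!\int B\,(f'f_*'-ff_*)\log\frac{f'f_*'}{ff_*}\,
d\sigma dv_*dvdxdt<\infty .
\end{equation}

\stm{Definition.} {\it A DiPerna--Lions solution of Eq.(B) is any limit $f$ as in
Proposition 1.1.}

\stm{Proposition 1.2} (Lions \cite{Lions}; see \cite{D90} for weak convergence).
{\it Let $f$ be a DiPerna--Lions solution and $t_k\to\infty$. Along a
subsequence, $f(t_k+\cdot)$ converges strongly in
$L^1((0,1)\times\T\times\R^3)$ to a Maxwellian that does not depend on $t$ or
$x$.}

\subsection{The main results}

\stm{Theorem 1.} {\it Assume \eqref{kernel} and \eqref{data}, and let $f$ be any
DiPerna--Lions solution of Eq.(B) with initial datum $f_0$.

{\rm (I) (Conservation Laws).} Mass, momentum and energy are conserved for all
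$t\ge0$, and
$\partial_t\int(1,v)f\,dv+\partial_x\int v_1(1,v)f\,dv=0$ in the sense of
distributions.

{\rm (II) (Uniform Moment Estimates).} There are $\kappa=\kappa(\gm,b_0,b_1)>0$
and $C=C(\gm,b_0,b_1,H_0)$ such that for all $R\ge1$
\begin{equation}\label{tail}
\sup_{t\ge0}\int_{|v|\ge R}|v|^2f(t)\,dxdv\le
C\int|v|^2\min\Big\{1,\frac{|v|^\kappa}{R^\kappa}\Big\}f_0\,dxdv .
\end{equation}
In particular $\sup_{t\ge0}\|f(t)\|_{L^1_s}\le C_s\|f_0\|_{L^1_s}$ for
$2<s<2+\kappa$.

{\rm (III) (Strong Convergence).}}
\begin{equation}\label{conv}
\lim_{t\to\infty}\|f(t)-M\|_{L^1_2}=0 .
\end{equation}

\stm{Remarks.} (1) The theorem also covers a gas between two specularly
reflecting plates. One extends the datum by
$f_0(-x,-v_1,v_\perp)=f_0(x,v_1,v_\perp)$, a symmetry that \eqref{approx}
preserves.

(2) No rate in \eqref{conv} can hold for the whole class \eqref{data}. By
\cite[Theorem 2]{CCL}, the convergence can be arbitrarily slow already for
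homogeneous data. We do not prove a rate for better data, and we make no claim
about renormalized solutions that are not limits of \eqref{approx}, or about the
very soft range $\gm\le-2$.
\medskip

A fast particle is slowed only where there is gas to slow it. The next result
supplies that gas everywhere. Lower bounds for inhomogeneous solutions usually
presuppose upper bounds on the hydrodynamic fields, as in \cite{Mou}. None are
needed here.

\stm{Theorem 2.} {\it Under the hypotheses of Theorem 1 there are
$t_0,K_0,c_0>0$, depending only on $\gm,b_0,b_1,H_0$, such that}
$$\int_{|v|\le K_0}f(t,x,v)\,dv\ge c_0\qquad\mbox{\it for all }t\ge t_0
\mbox{ \it and a.e. }x\in\T .$$

The main difficulty lies in \eqref{tail}. Bony's functional counts the pairs of
particles that cross in the $x$ direction, with the weight $z_1^2$. It does not
see {\em tangential} collisions, those with $|z_1|\ll|z|$. Cercignani's work
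\cite{C95,C05} suggests two remedies. One can compare tangential and crossing
collisions through the entropy production. But this counts each collision once,
while the energy it moves is of order $|z|^2$. Or one can use the fact that
tangential collisions consume the transversal energy $|v_\perp|^2$. But
collisions with the bulk restore that energy at a rate comparable to the
friction. Moreover, this second argument needs a slowly varying weight, and
such a weight receives a constant input from the bulk.

Two new ingredients remove these obstacles. The first is Lemma 3.1: the integral
of the density along a line, averaged over the lines through {\em any} given
point, is bounded by the energy and the entropy. This gives Theorem 2. It also
shows that a fast particle just scattered by the bulk is very likely to have its
next collision with the bulk again. So we need not charge such particles for
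their transversal energy. The second is Proposition 4.1: in a time of order
$r^k$, for any fixed $k$, a suitably weighted count of the collisions with energy
above $r^2$ stays bounded. This lets us cut off the slowly varying weight at a
negligible cost.

The spreading of $v_1$ by a collision was exploited, in another form, in
\cite{BCP}. Our use of the entropy production at small relative velocities
follows Villani \cite{V98} and \cite{CCL}.

\section{Basic Lemmas on Collisions and Crossings}

From now on, except in the proofs of Theorems 1 and 2, $f$ stands for $f_n$. We
write $\alpha=\alpha_n$, $\rho=\rho_n$, and $Q=Q^+-\nu f$ for the right side of
\eqref{approx}. When no variables are shown, $\int$ is over $(x,v)$ and $\iint$
is over $(x,v,v_*)$. The constants $c,C>0$ depend only on $\gm,b_0,b_1,H_0$ and
on the parameters shown as subscripts. They never depend on $n$.

Let $E=|v|^2+|v_*|^2=2|V|^2+|z|^2/2$. For a function $\Theta(x,v)$ put
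$$\Delta\Theta=\Theta'+\Theta_*'-\Theta-\Theta_*,\qquad
L\Theta=\int_{\Sp}b\,\Delta\Theta\,d\sigma,\qquad\mbox{so that}\quad
\int Q\Theta=\frac12\iint\alpha ff_*L\Theta .$$
Let $D(t)=\iint\alpha\int_{\Sp}b\,(\sqrt{f'f_*'}-\sqrt{ff_*})^2d\sigma$. Since
$(y-y')\log(y/y')\ge4(\sqrt y-\sqrt{y'})^2$, the conservation laws and the
$H$-theorem give
\begin{equation}\label{apriori}
\int f=1,\quad\int|v|^2f\le4,\quad
\int f\log^+f+\int_\T\rho\log^+\rho\,dx\le C,\quad\int_0^\infty D\,dt\le C .
\end{equation}

\stm{Lemma 2.1.} {\it If $|z|^2\le E/4$, the ball with diameter $[v,v_*]$ lies in
$\{E/8\le|w|^2\le E\}$. For every $\Theta\in C^2(\R^3)$ and every collision,}
\begin{equation}\label{star}
|\Delta\Theta|\le C|z|^2\Big(\sup_{E/8\le|w|^2\le E}|\nabla^2\Theta(w)|
+\frac1E\sup_{|w|^2\le E}|\Theta(w)|\Big).
\end{equation}

\pf We always have $(|V|+|z|/2)^2\le E$. If $|z|^2\le E/4$, then
$|V|^2\ge7E/16$, so $|V|-|z|/2\ge\sqrt{E/8}$. In this case \eqref{star} follows
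by Taylor expansion at $V$. Otherwise bound each of the four terms of
$\Delta\Theta$ separately.\epf

It is convenient to group pairs into collision spheres. Fix $t,x,V,|z|$; this
fixes $E$ and $\alpha$. Regard $p(\omega)=ff_*$ as a function of
$\omega=z/|z|$, so that $f'f_*'=p(\sigma)$, and set
$$p_0=\int_{\Sp}p\,d\omega,\qquad p_1=\int_{\Sp}p\,\omega_1^2\,d\omega,\qquad
d=\int_{\Sp\times\Sp}b\,\big(\sqrt{p(\sigma)}-\sqrt{p(\omega)}\big)^2
d\sigma d\omega .$$
The integral of $\alpha d$ with respect to $|z|^2d|z|\,dVdx$ is $D$.

\stm{Lemma 2.2.} {\it {\rm (I)}
$p_0\le Cd+C\int_{\Sp}p\,\omega_1^2\one_{\{|v|^2,|v_*|^2\ge E/4\}}d\omega$.

{\rm (II)} If $|\Delta\Theta|\le A$ on the sphere, then
$|\int_{\Sp}pL\Theta\,d\omega|\le CA\sqrt{dp_0}$.

{\rm (III)} If also $L\Theta\le A(\omega_1^2-a)$ with $a>0$, then
$\int_{\Sp}pL\Theta\,d\omega\le CA\sqrt{dp_1/a}$.}

\pf We have $|v'|^2=E/2+|z|V\cdot\sigma$ and $|z||V|\le E/2$. Hence
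\begin{equation}\label{half}
E/4\le|v'|^2,|v_*'|^2\le3E/4\qquad\mbox{on at least half of }\Sp .
\end{equation}
The subset $\Sigma$ where also $|\sigma_1|\ge1/4$ has measure at least $\pi$. To
get (I), integrate
$p(\omega)\le2p(\sigma)+2(\sqrt{p(\sigma)}-\sqrt{p(\omega)})^2$ over
$\omega\in\Sp$ and $\sigma\in\Sigma$. By antisymmetry,
$$\int_{\Sp}pL\Theta\,d\omega=\frac12\int_{\Sp\times\Sp}b\,
(p(\omega)-p(\sigma))\Delta\Theta\,d\sigma d\omega,$$
and (II) follows from the Cauchy--Schwarz inequality. In (III) the integral is at
most $A(p_1-ap_0)$. So either it is nonpositive, or $p_0\le p_1/a$ and (II)
applies.\epf

We measure the activity of the collisions with energy at least $r^2$ by
$$N(r)=\iint\alpha ff_*\,\frac{|z|^2\min\{1,|z|^2\}}{E}\,\one_{\{E\ge r^2\}},
\qquad r\ge1 .$$

\stm{Lemma 2.3.} {\it Let $I\subset[r^2,\infty)$ be an interval, and suppose
$|\Delta\Theta|\le A|z|^2/E$ whenever $E\in I$. Then
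$|\iint\alpha ff_*L\Theta\,\one_{\{E\in I\}}|\le CA(N(r)+D)$.}

\pf The part $|z|\ge1$ is at most $CAN(r)$. For $|z|<1$ use Lemma 2.2(II),
$|z|^2\sqrt{dp_0}\le d+|z|^4p_0$ and $E\ge1$.\epf

The next lemma is a weighted form of Bony's identity \cite{Bony,C95}. Let $\ell$
be the periodic function equal to $\frac12-x$ on $(0,1)$.

\stm{Lemma 2.4.} {\it Let $f_1,f_2\ge0$ be Lipschitz in $(t,x)$ and, with their
derivatives, rapidly decreasing in $v$. Let $\Omega(v,v_*)\ge0$ be bounded, and
define
$$\Psi(x,v)=\int\ell(x-y)z_1\Omega f_2(y,v_*)\,dydv_*,\qquad
\widetilde\Psi(y,v_*)=\int\ell(x-y)z_1\Omega f_1(x,v)\,dxdv,$$
$$\cB=\int f_1\Psi,\qquad X=\iint z_1^2\Omega f_1f_{2*},\qquad
Y=\int z_1^2\Omega f_1(x,v)f_2(y,v_*)\,dxdydvdv_* .$$
Then}
$$\frac{d\cB}{dt}=X-Y+\int\Psi\,\Tr f_1+\int\widetilde\Psi\,\Tr f_2 .$$

\pf Insert $\partial_tf_i=\Tr f_i-v_1\partial_xf_i$, integrate by parts in $x$
and in $y$, and use $\ell'=\delta_0-1$.\epf

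We record one application. Fix a smooth $0\le\chi\le1$, equal to $1$ on $[1/3,2]$
and supported in $[1/4,3]$. For $\vr\ge4$ take $f_1=f_2=f$ and
$\Omega=\chi(|v|/\vr)\chi(|v_*|/\vr)$. Denote the resulting quantities by
$\cB_\vr,X_\vr,Y_\vr$, and put $\Psi_\vr=\Psi+\widetilde\Psi$. The mass
$m_\vr=\int f\chi(|v|/\vr)$ is at most $C\vr^{-2}$. The function $\Psi_\vr$ is
supported in $\vr/4\le|v|\le3\vr$, and
$|\Psi_\vr|+\vr^2|\nabla_v^2\Psi_\vr|\le C\vr m_\vr\le C/\vr$. With
\eqref{star} we obtain
\begin{equation}\label{shell}
\begin{gathered}
\frac{d\cB_\vr}{dt}=X_\vr-Y_\vr+\int Q\Psi_\vr,\qquad
|\cB_\vr|\le C\vr^{-3},\qquad Y_\vr\le C\vr^2m_\vr^2\le Cm_\vr,\\
|\Delta\Psi_\vr|\le\frac C\vr\,\frac{|z|^2}E\,\one_{\{E\ge\vr^2/16\}} .
\end{gathered}
\end{equation}
Note that $\Omega=1$ if $\vr^2\le E<4\vr^2$ and $|v|^2,|v_*|^2\ge E/8$.

\section{Optical Depth and the Absence of Vacuum}

At each time the entropy bounds the mass of an interval of length $s$ by
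$C/|\log s|$. This just fails to be integrable against $ds/s$. The following
lemma gains the missing amount by moving all these intervals to a single time.

\stm{Lemma 3.1.} {\it Let $0\le\tilde\rho\le\rho$ with
$\sup_t\int_\T\tilde\rho\,dx\le\tilde m$. For all $t\ge0$, $x\in\T$, $U\ge1$ and
$T>0$,
\begin{equation}\label{fan}
\int_0^\infty e^{-s/T}\int_{-U}^U\tilde\rho(t\pm s,x\pm cs)\,dc\,ds
\le C+3UT\tilde m ,
\end{equation}
where for the minus sign $s$ is restricted to $s\le t$.}

\pf Regard the densities as periodic on $\R$. The inner integral equals
$s^{-1}\int_{|y-x|\le Us}\tilde\rho(t\pm s,y)dy$. For $s\ge1/U$ it is at most
$3U\tilde m$.

For $a=Us<1$, take $0\le\zeta\le1$ equal to $1$ for $|y-x|\le\sqrt a$ and to $0$
for $|y-x|\ge2\sqrt a$, with $|\zeta'|\le a^{-1/2}$. Test the continuity equation
with $\zeta$. Since $\int|v_1|f\le2$ and $s\le a$,
$$\int_{|y-x|\le a}\rho(t\pm s,y)\,dy\le
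\int_{|y-x|\le2\sqrt a}\rho(t,y)\,dy+C\sqrt a .$$
The integral of the right side against $da/a$ over $(0,1)$ is
$$2\int_{|y-x|\le2}\rho(t,y)\log\frac2{|y-x|}\,dy+C .$$
This is bounded, by \eqref{apriori} and the inequality
$\rho\beta\le\rho\log^+\rho+e^\beta$ with $\beta=\frac12\log(2/|y-x|)$.\epf

\stm{Lemma 3.2.} {\it There are $t_0,c_0>0$ and $K_0\ge1$ such that
$u^0=\min\{f,1\}\one_{\{|v|\le K_0\}}$ satisfies $\int u^0dv\ge c_0$ for all
large $n$, all $t\ge t_0$ and all $x$.}

\pf By \eqref{apriori} there is $K_1\ge1$ such that, for large $n$, the function
$$\tilde u=\min\{f,K_1\}\one_{\{|v|\le K_1\}}\one_{\{\rho\le n\}}$$
has $\int\tilde u\ge1/2$ at all times. Put $K_0=2K_1$ and, with $s_0\ge1$ to be
chosen,
$$P=\int_{\R^3\times\Sp}\tilde u'\tilde u_*'\one_{\{|z|\ge1/s_0\}}\,d\sigma dv_* .$$
Then $P\le C$, $P=0$ for $|v|>K_0$, and $Q^+\ge cP$ for $n\ge\max\{s_0,K_0\}$.
Since $\sigma_1$ is uniformly distributed on $[-1,1]$,
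$$\bar P(t,y,c):=\int P(t,y,c,v_\perp)\,dv_\perp=
\int\tilde u\tilde u_*\one_{\{|z|\ge1/s_0\}}\frac{4\pi}{|z|}
\one_{\{|c-V_1|\le|z|/2\}}\,dvdv_* .$$
Let $s\ge s_0$. An interval of length $|z|\ge1/s$ contains at least $s|z|/2$
points of any translate of $s^{-1}{\bf Z}$. Therefore
\begin{align*}
\int P(t-s,x-v_1s,v)\,dv
&=\frac1s\int_0^1\sum_{j\in{\bf Z}}\bar P\Big(t-s,y,\frac{x-y+j}s\Big)dy\\
&\ge2\pi\iint\tilde u\tilde u_*\one_{\{|z|\ge1/s_0\}}
\ge2\pi\Big(\frac14-\frac{4\pi K_1}{3s_0^3}\Big).
\end{align*}
Fix $s_0$ so that this is at least $1$, and put $t_0=s_0+1$. For $t\ge t_0$,
Duhamel's formula gives $f(t,x,v)\ge c\,e^{-\tau(v)}\Gamma(v)$, where
$$\Gamma(v)=\int_{s_0}^{t_0}P(t-s,x-v_1s,v)\,ds,\qquad
\tau(v)=\int_0^{t_0}\nu(t-s,x-v_1s,v)\,ds .$$
We have $\Gamma\le C$ and $\int_{|v|\le K_0}\Gamma\,dv\ge1$. So $\Gamma\ge c$ on
a subset of $\{|v|\le K_0\}$ of measure at least $c$. Because $\gm>-2$,
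\begin{equation}\label{plane}
\int_{|v_\perp|\le U}|v-w|^\gm\,dv_\perp\le CU^{2+\gm}\qquad
\mbox{for all }v_1,\ w,\ U .
\end{equation}
Together with \eqref{fan} for $T=t_0$, this yields
$\int_{|v|\le K_0}\tau\,dv\le C$. By Chebyshev's inequality, $\tau\le C$ on half
of the set where $\Gamma\ge c$. The lemma follows.\epf

\noindent{\bf Proof of Theorem 2.} By Lemma 3.2,
$\int_{|v|\le K_0}f_n(t,x,v)dv\ge c_0$ for $t\ge t_0$. This inequality passes to
the weak limit.\epf

We shall use Lemma 3.2 in the following form. Let $0\le\Pi(v)\le|v|^2$ vanish for
$|v|<2K_0$. Then for $t\ge t_0$
\begin{equation}\label{lower}
\int f\,\Pi\,|v|^\gm\le C\iint\alpha fu^0_*\,\Pi(v)+e_n,\qquad
e_n=C(\log n)^{\gm/2}.
\end{equation}
Indeed, $\alpha\ge c|v|^\gm$ if $\rho\le n$, $2K_0\le|v|\le n/2$ and
$|v_*|\le K_0$. The set where $\rho>n$ or $|v|>n/2$ carries mass at most
$C/\log n$. By H\"older's inequality its contribution to $\int f|v|^{2+\gm}$ is at
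most $e_n$. In particular,
\begin{equation}\label{lowerN}
\int_{|v|\ge r}f|v|^\gm\le CN(r)+e_n,\qquad r\ge2K_0,\quad t\ge t_0 .
\end{equation}

\section{Counting the Energetic Collisions}

Up to entropy production, energetic collisions are no more frequent than
crossings of {\em two} fast particles, and these are quadratically rare. This
gives a recursion in $r$.

\stm{Proposition 4.1.} {\it For all $k>0$, $r\ge1$, $t_1\ge0$, $T>0$ and all
large $n$,}
$${\cal N}(r):=\int_{t_1}^{t_1+T}N(r)\,dt\le C_k\,(1+Tr^{-k}+Te_n).$$

\pf We have $|z|^2\le2E$ and $\alpha\min\{1,|z|^2\}\le1$. So Lemma 2.2(I) gives
$$N(1)\le CD+C\iint z_1^2ff_*,\qquad
N(r)\le CD+C\sum_{\vr=r,2r,4r,\dots}\vr^{-2}X_\vr\quad(r\ge4).$$
Apply Lemma 2.4 with $f_1=f_2=f$ and $\Omega=1$. Then $\Psi$ and
$\widetilde\Psi$ are collision invariants, and $|\cB|+Y\le C$. Hence
${\cal N}(1)\le C(1+T)$.

Now let $r\ge8K_0$. By \eqref{shell} and Lemma 2.3, for $\vr\ge r$,
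$$X_\vr\le\frac{d\cB_\vr}{dt}+Cm_\vr+\frac C\vr\,(N(r/4)+D).$$
The sum $\sum\vr^{-2}m_\vr$ is always bounded. For $t\ge t_0$, \eqref{lowerN}
gives
$$\sum_\vr\vr^{-2}m_\vr\le Cr^{-2-\gm}\int_{|v|\ge r/4}f|v|^\gm
\le Cr^{-2-\gm}(N(r/4)+e_n).$$
Summing over $\vr$ and integrating in time, we find
$${\cal N}(r)\le C(1+Te_n)+Cr^{-2-\gm}{\cal N}(r/4).$$
Choose $j$ with $j(2+\gm)\ge k$. For $r\ge4^j\cdot8K_0$, iterate $j$ times and
use ${\cal N}(4^{-j}r)\le{\cal N}(1)$. For smaller $r$ the bound on ${\cal N}(1)$
suffices.\epf

\section{Moment Estimates Uniform in Time}

We first construct the weights. Let $0<\ep\le1/4$; it will be fixed in Lemma 5.1.
For large $R$ put $r=R^{\ep/4}$ and
$$W(E)=\frac{y^\ep}{(1+y^\ep)^2}\quad\mbox{with }y=\frac E{R^2},\qquad\qquad
W_r(E)=W(E)\,\zeta(E/r^2).$$
Here $0\le\zeta\le1$ is smooth, vanishes on $[0,1]$ and equals $1$ on
$[2,\infty)$. The function $W\le1$ varies slowly:
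\begin{equation}\label{slow}
\xi^\ep\le\frac{W(\xi E)}{W(E)}\le\xi^{-\ep}\quad(0<\xi\le1),\qquad
E|W'|+E^2|W''|\le C\ep W .
\end{equation}
In particular $E^{1/2}W(E)$ is increasing. Define the convex function $\varphi$
by $\varphi(0)=\varphi'(0)=0$ and $\varphi''(E)=W_r(E)/E$, and set
$$\phi(v)=\varphi(|v|^2),\qquad\psi(v)=|v_\perp|^2W_r(|v|^2),\qquad
\Phi=\phi+\lambda\psi .$$
These functions vanish for $|v|\le r$. Let $\cH=\{E\ge r^2/\ep^2\}$.

\stm{Lemma 5.1.} {\it There are $\ep,\lambda,c_1,C_1>0$, depending only on
$b_0,b_1$, with the following properties.

{\rm (I)} With $y=|v|^2/R^2$,
$$|v|^2(1-2y^{-\ep}-2R^{-\ep})\le\ep\phi\le|v|^2\min\{1,y^\ep\},\qquad
0\le\psi\le|v|^2\min\{y^\ep,y^{-\ep}\}.$$

{\rm (II)} $|\Delta\Phi|\le(C_1-1)W(E)|z|^2$ for all collisions, and on $\cH$
$$L\Phi\le W(E)\,(C_1z_1^2-2|z|^2).$$

{\rm (III)} Given $K$, if $R$ is large enough, then $L\phi\le-c_1W(E)|v|^2$ on
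$\cH\cap\{|v_*|\le K\}$.}

\pf (I) A primitive of $\ep W(E)/E$ is $y^\ep/(1+y^\ep)$, and
$(2r^2/R^2)^\ep\le2R^{-\ep}$. Hence
$1-y^{-\ep}-2R^{-\ep}\le\ep\varphi'\le\min\{1,y^\ep\}$, and we integrate once
more. The bound on $\psi$ is immediate.

(II) In this part the constants do not depend on $\ep$. Fix $E$. We do not change
$\Delta\phi$ if we replace $\phi$ by
$$\tilde\phi(w)=\varphi(|w|^2)-\varphi(E)-\varphi'(E)(|w|^2-E).$$
By \eqref{slow}, $0\le\tilde\phi\le\int_0^EW\le2EW(E)$ for $|w|^2\le E$, and
$|\nabla^2\tilde\phi|\le CW(E)$ for $E/8\le|w|^2\le E$. The same bounds hold for
$\psi$. Thus \eqref{star} gives $|\Delta\phi|+|\Delta\psi|\le CW(E)|z|^2$.

On $\cH$, consider $\tilde\psi(w)=|w_\perp|^2(W_r(|w|^2)-W(E))$. Since
$E/8\ge2r^2$, we have $|\nabla^2\tilde\psi|\le C\ep W(E)$ for
$E/8\le|w|^2\le E$. Let $|w|^2=\xi E$ with $\xi\le1$. If $|w|^2\ge2r^2$, then
$|\tilde\psi|\le\xi(\xi^{-\ep}-1)EW(E)$. Otherwise $\xi\le2\ep^2$ and
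$|\tilde\psi|\le\xi^{1-\ep}EW(E)$. In both cases $|\tilde\psi|\le C\ep EW(E)$. So
$|\Delta\tilde\psi|\le C\ep W(E)|z|^2$.

Next, $\Delta|v_\perp|^2=\frac12(z_1^2-|z|^2\sigma_1^2)$. It follows that on $\cH$
$$L\psi\le W(E)\Big(2\pi b_1z_1^2-\frac{2\pi}3b_0|z|^2+C\ep|z|^2\Big).$$
Fix $\ep$ so small that $C\ep\le b_0$. Then take $\lambda$ large, and finally
$C_1$ large.

(III) The function $\xi\mapsto\varphi(E)-\varphi(\xi E)-\varphi((1-\xi)E)$
vanishes at $0$ and $1$. On $\cH$ its second derivative is at most $-EW(E)/2$.
Taking $\xi=|v'|^2/E$ we get
$$\Delta\phi\le-\tfrac14EW(E)\,\xi(1-\xi)+K^2\varphi'(E).$$
By \eqref{half}, $\xi(1-\xi)\ge3/16$ on half of the sphere. By \eqref{slow},
$\varphi'(E)\le\ep^{-1}E^\ep W(E)$, which is negligible against $EW(E)$ for large
$R$.\epf

From now on $\ep$ and $\lambda$ are fixed. Three more parameters,
$\delta,\mu\in(0,1)$ and $K\ge K_0$, will be chosen in this order. We write
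$o(1)$ for a quantity that tends to $0$ as $R\to\infty$ with $\delta,\mu,K$ fixed,
uniformly in $n$ and $t$. Split $f$ into a bulk and a remainder:
$$u=\min\{f,K\}\one_{\{|v|\le K\}},\qquad g=f-u,\qquad\nu=\nu_u+\nu_g .$$
By \eqref{apriori}, $\int g\le m$, where $m=m(K)\to0$ as $K\to\infty$. We take
$R$ so large that $2K\le r$. If a pair in $\cH$ has $u_*\ne0$, then $|v|>K$, so
$u=0$ and $g=f$ at $v$. The friction exerted by the bulk, and the corresponding
moment, are
$$G=\iint_{\cH}\alpha fu_*W(E)|v|^2,\qquad
F=\int_{|v|\ge r/4}fW(|v|^2)|v|^{2+\gm}\le4 .$$

We now single out the particles whose last collision was an energetic,
non-grazing collision with the bulk. Define $J(t,x,\cdot)$ by
$$\int J\Theta\,dv=\int_{\cH}\alpha fu_*\int_{|\cos\theta|\le1-\delta}
b\,(\Theta'+\Theta_*')\,d\sigma\,dvdv_*$$
for all $\Theta\ge0$. Then $0\le J\le Q^+$. Given $t_1\ge0$, let $h$ solve
\begin{equation}\label{h}
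\Tr h+(\nu+\mu\br v^\gm)h=J,\qquad h(t_1)=0 .
\end{equation}
Duhamel's formula shows that $0\le h\le f$. The next lemma says that these
particles rarely meet the remainder $g$.

\stm{Lemma 5.2.} {\it For all $t_2\ge t_1$,}
$$\int_{t_1}^{t_2}\!\!\int\nu_gh\psi\,dt\le
\int_{t_1}^{t_2}\Big[\Big(\frac{C_\delta m}\mu+o(1)\Big)G+o(1)F\Big]dt .$$

\pf By \eqref{h} and Fubini's theorem, the left side is at most
$\int_{t_1}^{t_2}\int J\psi\tau\,dt$, where
$$\tau(t,x,v)=\int_0^\infty e^{-\mu s\br v^\gm}\nu_g(t+s,x+v_1s,v)\,ds .$$
As $b$ is even, $v'$ and $v_*'$ contribute equally to $J$, and we only treat
$v'$. Fix $t,x,v$ and let $\vr=|v|\ge r$. For large $R$, the collisions in
question satisfy $\vr/2\le|z|\le2\vr$. Since $|v'-v|=|z|\sin\frac\theta2$ and
$|v'-v_*|=|z|\cos\frac\theta2$, they also satisfy
$$|v'-v|\ge\sqrt\delta\,\vr/3,\qquad\sqrt\delta\,\vr/5\le|v'|\le2\vr,\qquad
\psi(v')\le EW(E)\le2\vr^2W(E).$$
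In particular $\mu\br{v'}^\gm\ge1/T$ with $T=(3\vr)^{|\gm|}/\mu$. Write
$\tau=\tau_1+\tau_2$, where $\tau_1$ comes from the part of $g$ with speed below
$\sqrt\delta\vr/10$. The other part has mass at most $C_\delta\vr^{-2}$.

For the velocities $w$ entering $\tau_1$ we have $|v'-w|^\gm\le C_\delta\vr^\gm$.
For fixed $v_*$, the image of $d\sigma$ under $\sigma\mapsto v_1'$ has density at
most $C/\vr$, supported in $[-2\vr,2\vr]$. So Lemma 3.1 gives
$$\int_{|\cos\theta|\le1-\delta}\tau_1(v')\,d\sigma\le
C_\delta\vr^{\gm-1}(1+\vr Tm)\le C_\delta\Big(\frac1\vr+\frac m\mu\Big).$$
This accounts for the term with $G$.

For $\tau_2$ we average over $v_*$ as well. By Carleman's representation, the
image of $u_*\,d\sigma dv_*$ under $(\sigma,v_*)\mapsto v'$ has the density
$$\frac4{|v'-v|}\int_{v_*\in v'+(v'-v)^\perp}\frac{u_*}{|v-v_*|}\,dA(v_*),$$
where $dA$ is area on the plane. For $|v'-v|\ge\sqrt\delta\vr/3$ this is at most
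$C_{K,\delta}\vr^{-2}$. Integrate first in $v_\perp'$, using \eqref{plane}, and
then apply Lemma 3.1:
$$\int u_*\int_{|\cos\theta|\le1-\delta}\tau_2(v')\,d\sigma dv_*\le
C_{K,\delta}\,\vr^\gm(1+\vr T\vr^{-2})\le
C_{K,\delta}\Big(\vr^\gm+\frac1{\mu\vr}\Big)=o(1).$$
Since $\alpha\le C\vr^\gm$, this part contributes $o(1)F$.\epf

We can now prove the main estimate. Put
$\kappa=\frac\ep4\min\{1+\frac\gm2,|\gm|\}$.

\stm{Proposition 5.3.} {\it There is $R_0$ such that for $R\ge R_0$,
$n\ge n_0(R)$ and $0\le t_1\le t_2\le t_1+R^{10}$,}
\begin{equation}\label{main}
\int f(t_2)\phi+c\int_{t_1}^{t_2}F\,dt\le\int f(t_1)\Phi+CR^{-\kappa}.
\end{equation}

\pf Let $\eta=r^{-1-\gm/2}$. Each of $1/r$, $\eta$, $r^\gm$ and $r^2W(r^2)$ is at
most $R^{-\kappa}$.

\medskip\noindent{\bf Step 1: the Bony corrector.}
Apply Lemma 2.4 with $f_1=f$, $f_2=g$ and $\Omega=W_r(|v|^2)|v|^\gm$, and mark
the resulting quantities with the index $0$. For $Z$ standing for each of
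$\cB,X,Y,\Psi$, define
$$Z=C_2\Big(Z_0+\frac1\eta\sum_{\vr=r,2r,4r,\dots}W(\vr^2)Z_\vr\Big).$$
The constant $C_2$ depends only on $\gm,b_0,b_1$ and is fixed in Step 2.

Directly from the definitions, $|\cB_0|\le C/r$ and $Y_0\le(2m+Cr^{-2})F$. The
function $\Psi_0$ is $\Omega(v)$ times an affine function of $v_1$ with bounded
coefficients, so \eqref{star} gives $|\Delta\Psi_0|\le Cr^{-1}W(E)|z|^2$. For the
shells we use \eqref{shell} together with
$$\sum_\vr W(\vr^2)m_\vr\le C\eta^2F,\qquad
\vr^2W(\vr^2)\le CEW(E)\quad\mbox{for }\vr^2\le16E .$$
Altogether,
\begin{equation}\label{corr}
|\cB|\le\frac Cr,\qquad Y\le(2C_2m+o(1))F,\qquad
|\Delta\Psi|\le\frac Cr\,W(E)|z|^2\one_{\{E\ge r^2/16\}} .
\end{equation}

The function $\widetilde\Psi_0$ is affine in the velocity. Hence
$\int Q\widetilde\Psi_0=0$ and
$\int\widetilde\Psi_0\Tr g=-\int\widetilde\Psi_0\Tr u$. For speeds at most $K$ we
have $|\widetilde\Psi_0|\le F/r$. Also $\Tr u=Q\one_{\{f<K,\,|v|\le K\}}$ almost
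everywhere. The inequality $|y'-y|\le y+2(\sqrt{y'}-\sqrt y)^2$ then gives
$\int|\Tr u|\le C_K+2D$. With $\Theta=\Phi-\Psi$, we arrive at
\begin{equation}\label{step1}
\frac d{dt}\Big(\int f\Phi-\cB\Big)\le
\int Q\Theta-X+(2C_2m+o(1))F+CR^{-\kappa}D .
\end{equation}
By Lemma 5.1(II) and \eqref{corr}, for large $R$,
\begin{equation}\label{Theta}
|\Delta\Theta|\le C_1W(E)|z|^2\one_{\{E\ge r^2/16\}},\qquad
L\Theta\le W(E)(C_1z_1^2-|z|^2)\quad\mbox{on }\cH .
\end{equation}
We split
$$\int Q\Theta=\frac12\iint_{\cH^c}\alpha ff_*L\Theta
+\frac12\iint_{\cH}\alpha gg_*L\Theta+\iint_{\cH}\alpha fu_*L\Theta
=:I_1+I_2+I_3 .$$

\noindent{\bf Step 2: the terms $I_1$ and $I_2$.}
Outside $\cH$ we have $EW(E)\le Cr^2W(r^2)$. Lemma 2.3 therefore gives
\begin{equation}\label{I1}
I_1\le CR^{-\kappa}(N(r/4)+D).
\end{equation}
In $I_2$ we distinguish three ranges of $|z|$.

If $|z|^2\ge E/4$, then \eqref{Theta} gives
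$\alpha L\Theta\le CW(E)E^{\gm/2}z_1^2\le C(\Omega(v)+\Omega(v_*))z_1^2$, since
the faster particle has at least half of the energy. This range contributes at
most $CX_0$.

If $1\le|z|^2<E/4$, then $\alpha L\Theta\le C_1W(E)z_1^2$, and
$|v|^2,|v_*|^2\ge E/8$ by Lemma 2.1. This range contributes at most
$C\sum W(\vr^2)X_\vr$.

If $|z|<1$, then Lemma 2.1 shows that $g=f$ on the whole collision sphere. Apply
Lemma 2.2(III) with $A=C_1W(E)|z|^2$ and $a=1/C_1$. As $\alpha|z|^2W(E)\le1$,
$$\alpha\int_{\Sp}pL\Theta\,d\omega\le
\eta\,\alpha d+\frac C\eta\,\alpha W(E)^2|z|^4p_1\le
\eta\,\alpha d+\frac C\eta\,W(E)\int_{\Sp}p\,z_1^2\,d\omega .$$
This range contributes at most $\eta D+C\eta^{-1}\sum W(\vr^2)X_\vr$.

The constants in these three bounds do not depend on $C_2$. We fix $C_2$ so that
\begin{equation}\label{I2}
I_2\le X+R^{-\kappa}D .
\end{equation}

\noindent{\bf Step 3: collisions with the bulk.}
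In $I_3$, the parts $\phi$ and $\Psi$ of $\Theta$ contribute at most
$-(c_1-o(1))G$, by Lemma 5.1(III) and \eqref{corr}. For the part $\psi$, note
that $\psi_*=0$, that $\psi',\psi_*'\le2|v|^2W(E)$, and that the angles omitted
from $J$ have measure $4\pi\delta$. Hence
$$\iint_{\cH}\alpha fu_*L\psi\le
\int J\psi-\int\nu_uf\psi+C\delta G+CR^{-\kappa}N(r).$$
The last term bounds the part of $\int\nu_uf\psi$ that comes from pairs outside
$\cH$. For these pairs $|v|\ge r$, $|z|^2\ge cE$ and $\psi\le Cr^2W(r^2)$. On the
other hand, \eqref{h} and $h\le f$ give
$$\frac d{dt}\int h\psi\ge\int J\psi-\int\nu_uf\psi-\int\nu_gh\psi-\mu F .$$
Subtracting, we obtain
\begin{equation}\label{I3}
I_3-\lambda\frac d{dt}\int h\psi\le-(c_1-C\delta-o(1))G+\lambda\mu F
+\lambda\int\nu_gh\psi+CR^{-\kappa}N(r).
\end{equation}

\noindent{\bf Step 4: choice of the parameters.}
Let ${\cal L}=\int f\phi+\lambda\int(f-h)\psi-\cB$. Combine \eqref{step1} with
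\eqref{I1}--\eqref{I3}, integrate in time, and use Lemma 5.2:
\begin{align*}
{\cal L}(t_2)-{\cal L}(t_1)\le\int_{t_1}^{t_2}\Big[
&-\Big(c_1-C\delta-\frac{C_\delta m}\mu-o(1)\Big)G\\
&+(\lambda\mu+2C_2m+o(1))F+CR^{-\kappa}(N(r/4)+D)\Big]dt .
\end{align*}
It remains to compare $F$ with $G$. For $t\ge t_0$, apply \eqref{lower} and
$u^0\le u$ to the part $|v|\ge r/\ep$ of $F$, and \eqref{lowerN} to the rest. For
$t<t_0$ use $F\le Cr^\gm$. The result is
$$F\le C_3G+CR^{-\kappa}\big(N(r/4)+\one_{\{t<t_0\}}\big)+Ce_n,$$
where $C_3$ does not depend on $\delta$, $\mu$ or $K$.

Choose $\delta$ small, then $\mu$ small, then $K$ large, and then $R_0$ large, so
that the coefficient of $G$ is at most $-c_1/2$ and that of $F$ is at most
$c_1/(4C_3)$. Take $n$ so large that $R^{11}e_n\le1$. Proposition 4.1 with
$k=40/\ep$ then gives $\int_{t_1}^{t_2}N(r/4)\,dt\le C$. We conclude that
$${\cal L}(t_2)+\frac{c_1}{4C_3}\int_{t_1}^{t_2}F\,dt\le
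{\cal L}(t_1)+CR^{-\kappa}.$$
Since $0\le h\le f$ and $|\cB|\le CR^{-\kappa}$, this proves \eqref{main}.\epf

\noindent{\bf Proof of Theorem 1: Conservation Laws.} Now $f$ is the limit
solution, and we show the dependence on $R$ by writing $\phi_R,\Phi_R,F_R$. By
Lemma 5.1(I), after enlarging $R_0$,
\begin{equation}\label{sandwich}
c|v|^2\one_{\{|v|\ge CR\}}\le\phi_R\le\Phi_R\le
C|v|^2\min\{1,(|v|/R)^{2\ep}\}.
\end{equation}
Fix $t$ and use \eqref{main} with $t_1=0$, $t_2=t$ and $R^{10}\ge t$. Since
$f_{0,n}\to f_0$ in $L^1_2$, we get
$$\lim_{R\to\infty}\limsup_{n\to\infty}\int_{|v|\ge R}|v|^2f_n(t)=0 .$$
So the weak convergence of $f_n(t)$ extends to test functions bounded by
$C\br v^2$. The conservation laws for $f_n$ now pass to the limit, with dominated
convergence in $t$ for the local ones. The same is true of \eqref{main}, which
therefore holds for $f$.\epf

\noindent{\bf Proof of Theorem 1: Uniform Moment Estimates.} We remove the
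restriction $t_2-t_1\le R^{10}$ by passing from $R$ to $R^2$. For $|v|\ge R^3$,
Lemma 5.1(I) gives $\Phi_R\le\phi_{R^2}+CR^{-\ep}|v|^2$. For $r\le|v|\le R^3$ we
have $W(|v|^2)|v|^\gm\ge cR^{-8}$, and for $|v|\le r$ we have $\Phi_R=0$. Thus at
every time
\begin{equation}\label{compare}
\int f\Phi_R\le\int f\phi_{R^2}+CR^8F_R+CR^{-\ep}.
\end{equation}

Suppose $t>R^{10}$. By \eqref{main} and \eqref{sandwich}, the integral of $F_R$
over $[t-R^{10},t]$ is at most $C$. So this interval contains a time $t'$ with
$F_R(t')\le CR^{-10}$. Use \eqref{main} on $[t',t]$ and then \eqref{compare}:
$$\int f(t)\phi_R\le\int f(t')\phi_{R^2}+CR^{-\kappa}.$$
If instead $t\le R^{10}$, then $\int f(t)\phi_R\le\int f_0\Phi_R+CR^{-\kappa}$.

Repeat this with $R^2,R^4,\dots$. The times do not increase, so the second case
is reached after finitely many steps. The errors add up to at most
$CR^{-\kappa}$. By \eqref{sandwich}, for all $t\ge0$ and $R\ge R_0$,
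$$\int_{|v|\ge CR}|v|^2f(t)\le
C\int|v|^2\min\{1,(|v|/R)^{2\ep}\}f_0+CR^{-\kappa}.$$
Now $\kappa\le2\ep$, and the integral on the right of \eqref{tail} is at least
$R^{-\kappa}\int_{|v|\ge1}|v|^2f_0\ge2R^{-\kappa}$. This gives \eqref{tail} for
large $R$. For bounded $R$ it follows from the conservation of energy.
Multiplying \eqref{tail} by $R^{s-3}$ and integrating over $R\ge1$ gives the
moment bound.\epf

\section{Convergence to Equilibrium}

The tail estimate identifies the Maxwellian in Proposition 1.2. It then remains
to pass from time averages to individual times.

\medskip\noindent{\bf Proof of Theorem 1: Strong Convergence.} Let
$t_k\to\infty$, and pass to a subsequence as in Proposition 1.2. By \eqref{tail},
the convergence there also holds with the weight $\br v^2$. By part (I), the
limiting Maxwellian then has mass $1$, momentum $0$ and energy $3$, so it is $M$.
Thus
\begin{equation}\label{avg}
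\int_0^1\|f(t_k+s)-M\|_{L^1}\,ds\to0 .
\end{equation}

Let $D(t)=\iint\int_{\Sp}B(\sqrt{f'f_*'}-\sqrt{ff_*})^2d\sigma$. By \eqref{diss},
$D$ is integrable on $(0,\infty)$. Fix $U>0$. The inequality
$|y'-y|\le(\sqrt{y'}-\sqrt y)^2+2\sqrt y\,|\sqrt{y'}-\sqrt y|$ gives
$$\int_{|v|\le U}\frac{|Q(f)|}{1+f}\le
D+C\sqrt D\,\Big(\iint_{|v|\le U}|z|^\gm f_*\Big)^{1/2}\le D+C_U\sqrt D .$$
Integrate the renormalized equation along characteristics from $t_k$ to $t_k+s$,
and average over $s\in(0,1)$. Since $M$ does not depend on $x$,
\begin{multline*}
\int_{|v|\le U}\big|\log(1+f(t_k))-\log(1+M)\big|\\
\le\int_0^1\|f(t_k+s)-M\|_{L^1}ds+\int_{t_k}^{t_k+1}(D+C_U\sqrt D)\,dt .
\end{multline*}
The right side tends to $0$ by \eqref{avg}. Hence $f(t_k)\to M$ in measure on
$\T\times\{|v|\le U\}$ for every $U$. The entropy bound makes $\{f(t_k)\}$
uniformly integrable, and \eqref{tail} controls its energy tails. By Vitali's
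theorem, $f(t_k)\to M$ in $L^1_2$. Every sequence of times tending to infinity has
a subsequence with this property, which proves \eqref{conv}.\epf

\end{document}
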